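\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem 3.1}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{theorem}
\newcommand{\tor}{\operatorname{Tor}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbf{F}}

\begin{document}

\title{Smooth toric threefolds are Koszul}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any field, the section ring of every ample line bundle $L$ on a smooth projective toric threefold is Koszul. In particular the toric ideal of every smooth lattice $3$-polytope is generated by quadrics. This settles B\o gvad's conjecture in dimension three. We write $L=2G+Y$, where $G$ is nef and $Y$ is an almost reduced invariant divisor, and we degenerate the section ring along $Y$. The limit is built from the second Veronese subring of the section ring of $G$ and from modules supported on toric surfaces. We show that it is Koszul by constructing a Koszul filtration whose members are sheaves on $Y$.
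\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field. A graded algebra $R=\bigoplus_{n\geq0}R_n$ with $R_0=k$ is \emph{Koszul} if $\tor_i^R(k,k)$ is concentrated in degree $i$ for every $i$. Such an algebra is generated in degree one and has quadratic relations. Quadratic relations alone do not imply Koszulness, and the usual way of proving that a toric ring is Koszul is to exhibit a Gr\"obner basis of quadrics, for instance by means of a regular unimodular flag triangulation of the underlying polytope.

It is natural to ask whether smoothness can take the place of such a triangulation. The question behind Caviglia's paper \cite{Ca} is whether a quadratic toric ring with an isolated singularity must be Koszul. He settled the first test case, the pinched Veronese, and his theorem was extended to other projections of Veronese varieties in \cite{CC} and \cite{Vu}. The pinched Veronese is not normal. The normal toric rings with an isolated singularity have the form
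$$R(X,L)=\bigoplus_{n\geq0}H^0(X,nL),$$
where $L$ is an ample line bundle on a smooth projective toric variety $X$. Equivalently they are spanned by the lattice points in the cone over a \emph{smooth} polytope, that is, a lattice polytope whose primitive edge directions at each vertex form a basis of the lattice. Oda asked whether $R(X,L)$ is always generated in degree one. B\o gvad's conjecture predicts that its relations are quadratic and, in its strong form, that it is Koszul. We refer to \cite{St}, \cite{Br} and \cite{BDGM} for these problems.

For surfaces the Koszul property follows from the work of Bruns, Gubeladze and Trung \cite{BGT}, who also proved it for the $c$-th multiple of any lattice $d$-polytope with $c\geq d$. It is known for polytopes cut out by classical root systems \cite{Pa}, for certain iterated fibrations \cite{BDGM}, for smooth combinatorial products of simplices \cite{CLL}, and for smooth reflexive polytopes of dimension at most nine \cite{QT}. For threefolds, Oda's question has recently received a positive answer: a first proof was communicated by Micha\l ek, and Curtis and Liu \cite{CL} gave a shorter one. Quadratic generation was known only for special threefolds. Ogata \cite{Og} recently obtained it for $\PP^1$-bundles over certain toric surfaces with at most eight invariant curves, and for a few other families.

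Section 3 contains the proof of the strong form of B\o gvad's conjecture for all threefolds.

\begin{maintheorem}
Let $X$ be a smooth projective toric threefold over a field $k$ and let $L$ be an ample line bundle on $X$. Then $R(X,L)$ is Koszul.
\end{maintheorem}

Generation in degree one is part of the conclusion, and we do not use \cite{CL}. The theorem answers the question of \cite{Ca} for normal rings of Krull dimension at most four, with no need to assume that they are quadratic (Corollary \ref{normal}). On the way we prove the conjecture for Cayley sums of any number of smooth polygons with the same normal fan (Corollary \ref{cayley}).

The general plan, a degeneration followed by a Koszul filtration for modules, is taken from \cite{Ca}. What makes it work here is the choice of the degeneration: the points of a smooth $3$-polytope with even coordinates span twice a lattice polytope, and apart from some easy cases this smaller polytope is reached by removing a single thin shell.

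\section{Koszul filtrations for sheaves, doubled polytopes and toric surfaces}

All algebras are commutative and non-negatively graded, with $k$ in degree zero. They are not assumed to be generated in degree one. Modules are graded and bounded below. We set
$$t_i^A(M)=\sup\{j:\tor_i^A(M,k)_j\neq0\},\qquad \reg_AM=\sup_i\,(t_i^A(M)-i),$$
so that $A$ is Koszul if and only if $\reg_Ak=0$. The next lemma is standard, see \cite{CHTV} and \cite{PP}. We recall the proof because we need it for maps that are not surjective.

\begin{lemma}\label{change}
Let $A\to B$ be a map of graded algebras and let $M$ be a $B$-module.\\
1) We have $t_i^A(M)\leq\max_{p+q=i}\,(t_p^B(M)+t_q^A(B))$.\\
2) If $\reg_AB\leq1$ then $\reg_BM\leq\reg_AM$.
\end{lemma}

\begin{proof}
For 1), view the minimal $B$-free resolution of $M$ as an exact complex of $A$-modules. For 2), we show by induction on $i$ that $\reg_AM\leq r$ implies $t_i^B(M)\leq i+r$. Since $M$ is generated in degrees at most $r$, this holds for $i=0$, and there is an exact sequence $0\to M'\to U\to M\to0$ with $U$ free over $B$ and generated in degrees at most $r$. Then $\reg_AU\leq r+1$, hence $\reg_AM'\leq r+1$. For $i>0$ we get $t_i^B(M)\leq t_{i-1}^B(M')\leq i+r$.
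\end{proof}

We write line bundles additively and put $E(N)=E\otimes N$. If $E$ is a globally generated coherent sheaf on a projective scheme $V$, we set
$$M_V(E)=\ker\bigl(H^0(E)\otimes\OO_V\to E\bigr).$$
The use of iterated kernels of this kind to prove Koszulness is classical, see for example \cite{Bu}.

Let $X$ be a projective variety with $H^0(\OO_X)=k$, let $L$ be a line bundle and let $Y$ be an effective Cartier divisor, possibly non-reduced. Put $L'=L-Y$ and assume that $H^1(X,aL+bL')=0$ for all $a,b\geq0$. Define
$$A=\bigoplus_{b\geq0}H^0(X,bL'),\qquad T=A\oplus\bigoplus_{a\geq1,\ b\geq0}H^0(Y,aL+bL').$$
Restriction and multiplication of sections make $T$ an algebra, which we grade by $a+b$. The ring $A$ is its quotient by the part with $a\geq1$. The following lemma plays the role of the passage to an initial ideal in \cite{Ca}.

\begin{lemma}\label{degeneration}
If $T$ is Koszul then $R(X,L)$ is Koszul.
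\end{lemma}

\begin{proof}
The chains $H^0(nL)\supseteq H^0(nL-Y)\supseteq\dots\supseteq H^0(nL-nY)\supseteq0$ form a multiplicative filtration of $R=R(X,L)$. Since $nL-bY=(n-b)L+bL'$, the vanishing of $H^1$ shows that the associated graded ring is $T$. The induced filtration of the bar complex gives $\dim_k\tor_i^R(k,k)_j\leq\dim_k\tor_i^T(k,k)_j$.
\end{proof}

To a coherent sheaf $E$ on $Y$ we attach a $T$-module and an $A$-module,
$$\Gamma(E)=\bigoplus_{a,b\geq0}H^0(E(aL+bL')),\qquad \overline\Gamma(E)=\bigoplus_{b\geq0}H^0(E(bL')).$$
We call $E$ \emph{acyclic} if $H^i(E(aL+bL'))=0$ for all $i>0$ and $a,b\geq0$. The next definition adapts the Koszul filtrations of \cite{CTV} and \cite{Ca} to this setting.

\begin{definition}\label{filtration}
A family $\FF$ of coherent sheaves on $Y$ is a \emph{Koszul filtration for sheaves} if:\\
1) Every $E\in\FF$ is acyclic and globally generated, and $\reg_A\overline\Gamma(E)\leq0$.\\
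2) The sheaf $\OO_Y(L)$, and the sheaf $M_Y(E)(L)$ for every $E\in\FF$, have finite filtrations with quotients in $\FF$.
\end{definition}

\begin{proposition}\label{criterion}
If $A$ is Koszul and there is a Koszul filtration for sheaves on $Y$, then $T$ is Koszul.
\end{proposition}

\begin{proof}
We prove by induction on $i$ that $t_i^T(A)\leq i$ and that $t_i^T(\Gamma(E))\leq i$ for all $E\in\FF$. A sheaf with a finite filtration by members of $\FF$ is acyclic, and $\Gamma$ is exact on the filtration. So for each $i$ the second bound extends to such sheaves.

Let $E\in\FF$. The map $H^0(E)\otimes T\to\Gamma(E)$ is onto for $a=0$ by 1), and for $a\geq1$ because $M_Y(E)(L)$ is acyclic. This settles the case $i=0$. The kernel $\Omega$ of this map fits in an exact sequence
$$0\longrightarrow\Gamma\bigl(M_Y(E)(L)\bigr)(-1)\longrightarrow\Omega\longrightarrow\overline\Omega\longrightarrow0,$$
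where $\overline\Omega=\ker(H^0(E)\otimes A\to\overline\Gamma(E))$ satisfies $\reg_A\overline\Omega\leq1$. Let $i>0$. The left term has $t^T_{i-1}\leq i$ by induction. So does the right term, by induction and Lemma \ref{change}. Hence $t_i^T(\Gamma(E))\leq i$. The kernel of $T\to A$ is $\Gamma(\OO_Y(L))(-1)$, so that $t_i^T(A)\leq i$ as well.

We now have $\reg_TA=0$ and $\reg_Ak=0$, and Lemma \ref{change} gives $\reg_Tk=0$.
\end{proof}

In our application $A$ will be the ring of a doubled polytope. Let $Q$ be a lattice polytope of dimension at most three. Denote by $k[Q]$ the algebra spanned by all the lattice points in the cone over $Q$, and by $S$ the symmetric algebra of $k[Q]_1$. If $Z$ is a union of faces of $Q$, let $k[Z]$ be the quotient of $k[Q]$ spanned by the lattice points in the cone over $Z$. For a graded module $M$ put $M^{(2)}=\bigoplus_nM_{2n}$. We use the fact, going back to \cite{ERT}, that passing to a Veronese subring divides the degrees of the syzygies.

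\begin{lemma}\label{double}
Let $A=k[Q]^{(2)}$, where $\dim Q\leq3$.\\
1) The algebra $A$ is Koszul.\\
2) If $M$ is a $k[Q]$-module with $t_0^S(M)\leq2$ and $\reg_SM\leq3$, then $\reg_AM^{(2)}\leq1$.\\
3) Let $Z$ be the union of two faces of dimension at most two, or of three faces of dimension at most one. The faces need not be distinct. If they have a common vertex, then $\reg_Ak[Z]^{(2)}=0$.
\end{lemma}

\begin{proof}
The ring $S^{(2)}$ is Koszul, and $S(-j)^{(2)}$ has regularity $\lceil j/2\rceil$ over it \cite{ABH}. Taking the even part of the minimal $S$-free resolution of a module $M$ as in 2), we obtain
\begin{equation}\label{half}
\reg_{S^{(2)}}M^{(2)}\leq\sup_i\,\bigl(\lceil t_i^S(M)/2\rceil-i\bigr)\leq1.
\end{equation}

We check that this applies to $M=k[Q]$. This ring is finite over $S$ and Cohen--Macaulay with negative $a$-invariant \cite[Chapter 6]{BH}, so $\reg_Sk[Q]\leq\dim Q$. Triangulate $Q$ using all its lattice points as vertices. A monomial $z$ of $k[Q]$ lies in the relative interior of the cone over some simplex $\tau$. If $v_i$ are the vertices of $\tau$, we can write $z=z_0+\sum n_iv_i$ with integers $n_i\geq0$, where $z_0=\sum\lambda_iv_i$ and $0\leq\lambda_i<1$. Suppose that $z_0\neq0$. Since $\tau$ contains no lattice points besides its vertices, both $z_0$ and $\sum_{\lambda_i\neq0}(1-\lambda_i)v_i$ have degree at least two. Hence $\tau$ is a tetrahedron and $z_0$ is an interior point of degree two. Thus $t_0^S(k[Q])\leq2$. By \eqref{half} we have $\reg_{S^{(2)}}A\leq1$, and 1) and 2) follow from Lemma \ref{change}.

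For 3) it suffices to apply 2) to the kernel $I$ of $k[Q]\to k[Z]$. For two faces that meet, neither containing the other, there is an exact sequence
$$0\to k[Z_1\cup Z_2]\to k[Z_1]\oplus k[Z_2]\to k[Z_1\cap Z_2]\to0,$$
and $\dim Z_1\cap Z_2\leq1$. A third edge is added by a sequence of the same form. It follows that $\reg_Sk[Z]\leq2$, and so $\reg_SI\leq3$. Let $z\in I$ be a monomial, written as above, so that $\tau\not\subseteq Z$. If $z_0\neq0$ then $z_0\in I$. If $z_0=0$ then all the $n_i$ are positive, and it is enough to find a vertex or an edge of $\tau$ that is not contained in $Z$. In the case of two faces, take the span of a vertex outside the first face and a vertex outside the second. In the other case $Z$ is a tree, so it cannot contain the boundary of a triangle. Therefore $t_0^S(I)\leq2$.
\end{proof}

We turn to the components of $Y$. On a smooth projective toric variety, in any characteristic, a line bundle $N$ is nef if and only if it has non-negative degree on the invariant curves. In that case it is globally generated and has no higher cohomology, and if it is also big then $K+N$ has no higher cohomology, where $K$ is the canonical bundle (see \cite{Fu} and \cite{Mu}).

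For the rest of the section $D$ is a smooth projective toric surface, and $M_E$ stands for $M_D(E)$. If $D\neq\PP^2$ then $D$ is an iterated blow-up of a Hirzebruch surface, so it has two adjacent invariant curves $C,C'$ with non-positive self-intersection. We fix them and put $p=C\cap C'$.

\begin{lemma}\label{peel}
Let $N$ be nef on $D\neq\PP^2$. Then $M_N$ has a finite filtration in which each quotient is either the ideal sheaf $\II_p$ or a line bundle $\OO_D(-B)$, where $B$ has degree one on two invariant curves and non-positive degree on all the others.
\end{lemma}

\begin{proof}
We use induction on $h^0(N)$. If the polygon of $N$ is a point then $M_N=0$. If it is a segment of length $m$, then $N$ is pulled back from $\OO_{\PP^1}(m)$ and $M_N=\OO_D(-B)^m$, where $B$ is a fiber.

If $N$ is ample then $N-C$ is nef, and the snake lemma gives an exact sequence
$$0\to M_{N-C}\to M_N\to M_D(N|_C)\to0.$$
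The subsheaves $N|_C(-jp)$, for $0\leq j\leq N\cdot C$, induce a filtration of the last term whose quotients are $\OO_D(-C)$ and copies of $\II_p$.

Suppose finally that $N$ is big but not ample. Then the normal cone at some vertex of its polygon contains rays of the fan of $D$ in its interior. These rays give a negative definite chain of curves on which $N$ is trivial. Contract $(-1)$-curves of the chain for as long as there are any and the chain has more than one component. We obtain a map $\pi:D\to D'$ to a smooth surface, and $N=\pi^*N'$. The image $\Theta$ of the chain, with its reduced structure, is either a single negative curve or a chain of curves of self-intersection at most $-2$. Thus $\Theta$ has non-positive degree on each of its components. It has degree one on the two neighboring curves, and there $N'$ has positive degree. Hence $N'-\Theta$ is nef, and $h^0(N'-\Theta)=h^0(N')-1$. The divisor $B=\pi^*\Theta$ has the required degrees by the projection formula. We have $N|_B\cong\OO_B$, and the snake lemma gives $0\to M_{N-B}\to M_N\to\OO_D(-B)\to0$.
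\end{proof}

\begin{definition}
A vector bundle $E$ on $D$ is \emph{good} if, for every nef $N$, the bundle $E(N)$ has no higher cohomology and $H^0(E)\otimes H^0(N)\to H^0(E(N))$ is onto. When $D=\PP^2$ we also require $E$ to be $0$-regular in the sense of Castelnuovo and Mumford, which implies the other conditions.
\end{definition}

Taking $N$ sufficiently ample shows that a good bundle $E$ is globally generated. It follows from the definition that $M_E(N)$ then has no higher cohomology for any nef $N$. Note also that the multiplication map above is onto whenever $H^1(E\otimes M_N)=0$. Part 1) of the next proposition is Fakhruddin's theorem \cite{Fa}, see also \cite{HNPS}.

\begin{proposition}\label{good}
Let $H$ be an ample line bundle on $D$.\\
1) $H$ is good.\\
2) If $E$ is good then $M_E(H)$ is good.\\
3) If $H^0(K_D+H)\neq0$ then $K_D+H$ is good.
\end{proposition}

\begin{proof}
On $\PP^2$ the bundles $\OO(n)$ with $n\geq0$ are $0$-regular, and if $E$ is $0$-regular then $M_E$ is $1$-regular. So assume $D\neq\PP^2$, and let $N$ be nef. For $B$ as in Lemma \ref{peel} the bundle $H-B$ is nef. So are the three line bundles in the resolution
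$$0\to H-C-C'\to(H-C)\oplus(H-C')\to\II_p(H)\to0,$$
because $C+C'$ has degree at most one on each invariant curve. By the lemma, $H^1(U\otimes M_N(H))=0$ for every vector bundle $U$ whose nef twists have no higher cohomology. Taking $U=\OO_D$ gives 1), and taking $U=M_E$ gives 2).

For 3), note first that $K_D+H$ is nef. Its degree on a curve of negative self-intersection is non-negative by adjunction, and its degree on any other invariant curve is non-negative because it is effective. Suppose that $D$ has at least five invariant curves. Then $H-B$ has positive degree on at least three of them, so it is big and $H^1(K_D+H-B)=0$. Moreover $H^1(\II_p(K_D+H))=0$ since $K_D+H$ is nef. Hence $H^1(M_N(K_D+H))=0$. Otherwise $D$ is a Hirzebruch surface, and its nef polygons are $\{0\leq y\leq m,\ 0\leq x\leq l+ny\}$ with $l,m\geq0$ and $n\geq0$ fixed. A lattice point in the sum of two such polygons is decomposed by splitting first $y$ and then $x$.
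\end{proof}

\begin{corollary}\label{cayley}
Let $H_1,\dots,H_r$ be ample line bundles on a smooth projective toric surface. Then $R=\bigoplus_{a_1,\dots,a_r\geq0}H^0(\sum a_iH_i)$, graded by $\sum a_i$, is Koszul.
\end{corollary}

\begin{proof}
For $E$ good and $0\leq j\leq r$ consider the $R$-module
$$\Gamma_j(E)=\bigoplus_{a_1,\dots,a_j\geq0}H^0(E(a_1H_1+\dots+a_jH_j)),$$
on which the components of $R$ involving $H_{j+1},\dots,H_r$ act as zero. It is a quotient of $H^0(E)\otimes R$. Filter the kernel according to the largest $i$ with $a_i>0$. The quotients are $\Gamma_i(M_E(H_i))(-1)$ for $i\leq j$ and $H^0(E)\otimes\Gamma_i(H_i)(-1)$ for $i>j$. By Proposition \ref{good} and induction on the homological degree, all the modules $\Gamma_j(E)$ have regularity at most zero. One of them is $\Gamma_0(\OO_D)=k$.
\end{proof}

\section{Smooth toric threefolds}

The proof of the main theorem has three parts. In the first we choose $Y$ so that $L-Y=2G$ with $G$ nef. The natural candidate is the sum of the facets at odd lattice distance from the origin. Removing them usually shortens an edge by at most two, and the new length is even, so it cannot be negative. This reasoning breaks down at some triangular facets, which have to be removed twice.

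In the second part we list the members of $\FF$. They are good bundles on the components of $Y$ and structure sheaves of a few small unions of faces. Lemma \ref{double} shows that they satisfy the first condition of Definition \ref{filtration}.

In the third part we check the second condition by dismantling $Y$: we remove first the interior lattice points of the facets, then those of the edges, and finally the vertices.

\begin{theorem}\label{main}
Let $X$ be a smooth projective toric threefold over a field $k$ and let $L$ be an ample line bundle on $X$. Then $R(X,L)$ is Koszul.
\end{theorem}

\begin{proof}
Let $P\subset\mathbb{R}^3$ be the smooth polytope of $L$. We use the same symbol for a union of proper faces of $P$ and for the corresponding reduced subscheme of $X$. For a facet $F$, let $h_F$ be the primitive integral affine function which vanishes on $F$ and is non-negative on $P$, and let $x_F$ be the equation of the divisor $F$. Then $L=\sum h_F(0)F$, and a lattice point $y\in P$ gives the section $s_y=\prod x_F^{h_F(y)}$ of $L$. On the affine chart of a vertex, the $x_F$ of the three facets through that vertex are coordinates, and all the ideals below are monomial in them.

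Let $e=F_1\cap F_2$ be an edge of lattice length $\ell=L\cdot e$, and let $F_3,F_4$ be the other facets through its endpoints. Then $F_3\cdot e=F_4\cdot e=1$ and
\begin{equation}\label{wall}
h_{F_3}+h_{F_4}+\alpha h_{F_1}+\beta h_{F_2}=\ell,
\end{equation}
where $\alpha=F_1\cdot e$ and $\beta=F_2\cdot e$ are the self-intersections of $e$ in $F_2$ and in $F_1$.

We set aside two cases. If $P$ has at most five facets, it is combinatorially a tetrahedron or a triangular prism. It then has a regular unimodular flag triangulation \cite{CLL}, so its ring is Koszul. If $P$ has two parallel facets at lattice distance one, then it is their convex hull. As $P$ is simple, these two facets have the same normal fan, and Corollary \ref{cayley} applies with $r=2$. From now on we assume that
\begin{equation}\label{standing}
\text{$P$ has at least six facets, and $h_F+h_{F'}\neq1$ for all facets $F,F'$.}
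\end{equation}

Two facets that meet share an edge, and we call them \emph{adjacent} or \emph{neighbors}. A facet is \emph{hollow} if it has no interior lattice point. By the classification of lattice polygons without interior points, a hollow facet is a unimodular triangle, twice a unimodular triangle, or a \emph{trapezoid}. By the latter we mean a quadrilateral with two edges, its \emph{rows}, on consecutive parallel lattice lines. In particular a hollow facet has at most four edges. A \emph{chord} of a union of faces $Z$ is an edge that is not contained in $Z$ but has both endpoints in $Z$.

\begin{claim}\label{chords}
No two triangular facets meet, and a triangular facet has at most one hollow neighbor. Moreover let $Z$ be the union of two adjacent hollow facets, or the union of a facet and some adjacent triangles. Then $Z$ contains every proper face whose vertices it contains.
\end{claim}

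\noindent\emph{Proof of the claim.} We work in the triangulated sphere dual to $P$, which has at least six vertices. Let $F_1,F_2$ be adjacent facets with at most four edges each. Removing $F_2$ from the link of $F_1$, and $F_1$ from the link of $F_2$, leaves two paths of length at most two with the same ends. A chord of $F_1\cup F_2$ would give an edge common to both paths. The paths would then coincide, and the stars of $F_1$ and $F_2$ would form a sphere with at most five vertices. So $F_1\cup F_2$ has no chord. Two adjacent triangles would have a chord, and the third edge of a triangle is a chord of the union of its other two neighbors. This proves the first sentence.

Now let $Z$ consist of a facet $F$ and some adjacent triangles. A chord of $Z$ has an endpoint outside $F$, lying on one of the triangles $\Delta$. It must be the edge $F'\cap F''$, where $F,F',F''$ are the neighbors of $\Delta$. If its other endpoint lies on $F$, then $F$ is a triangle meeting $\Delta$. If it lies on another triangle $\Delta'$ of $Z$, then $F,F',F'',\Delta,\Delta'$ are all the vertices of the sphere. Both are impossible.

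Finally, in either case, a facet outside $Z$ with all its vertices in $Z$ would have all its edges in $Z$, and so all its neighbors would be in $Z$. There are at least three neighbors. This is absurd in the first case, and in the second it gives two adjacent triangles. The claim is proved.

\medskip
Let $\Delta$ be a unimodular triangular facet with neighbors $F_1,F_2,F_3$. Then
$$h_{F_1}+h_{F_2}+h_{F_3}=1+\nu_\Delta h_\Delta,$$
where $\OO_{\PP^2}(-\nu_\Delta)$ is the normal bundle of $\Delta$. We have $\nu_\Delta\geq1$. Indeed if $\nu_\Delta=0$ the lattice points of $P$ lie on three lines, and if $\nu_\Delta<0$ there are at most four of them, whereas $P$ has at least eight vertices by \eqref{standing}.

Call a facet $F$ \emph{odd} if $h_F(0)$ is odd. Call it \emph{special} if it is a unimodular triangle which is not odd and whose three neighbors are odd. Set $m_F=1$ if $F$ is odd, $m_F=2$ if $F$ is special, and $m_F=0$ otherwise. Define
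$$Y=\sum m_FF,\qquad G=\sum\tfrac12\bigl(h_F(0)-m_F\bigr)F.$$
Thus $G$ is an integral divisor and $L-Y=2G$.

\begin{claim}\label{nef}
The divisor $G$ is nef.
\end{claim}

\noindent\emph{Proof of the claim.} Suppose not, and among the edges with $G\cdot e<0$ choose one of minimal length $\ell$. Then $(L-Y)\cdot e\leq-2$. On a smooth toric surface other than $\PP^2$, an invariant curve of positive self-intersection $c$ is linearly equivalent to a sum of at least two invariant curves. To see this, take $(0,1)$ as its ray and $(1,0),(-1,-c)$ as the neighboring rays, and note that all the other rays have negative second coordinate. By minimality, $e$ therefore has non-positive self-intersection in each non-triangular facet containing it.

Suppose that $e$ lies in a triangle $\Delta$, with neighbors $F_1,F_2,F_3$. These are not triangles, so $m_{F_i}\leq1$ and $\Delta\cdot e\leq0$. The inequality
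$$\ell-(\Delta\cdot e)\,m_\Delta-m_{F_1}-m_{F_2}-m_{F_3}\leq-2$$
forces $\ell=1$, $m_{F_i}=1$ and $\nu_\Delta m_\Delta=0$. So $\Delta$ is a unimodular triangle with three odd neighbors and $m_\Delta=0$, contrary to the definition of $m_\Delta$.

Hence $e$ lies in no triangle, and $\alpha,\beta\leq0$ in \eqref{wall}. From
$$\ell-\alpha m_{F_1}-\beta m_{F_2}-m_{F_3}-m_{F_4}\leq-2$$
we see that one of $F_3,F_4$ is special, say $F_3$. Then $F_1$ and $F_2$ are odd, and $\ell-\alpha-\beta\leq m_{F_4}$. If $m_{F_4}=1$ this gives $h_{F_3}+h_{F_4}=1$, against \eqref{standing}. So $F_4$ is special too, $\ell\leq2$, and we may assume that $\beta=0$. In the coordinates $(h_{F_2},h_{F_3})$ the polygon $F_1$ has the edges $[0,1]\times\{0\}$ and $[0,1]\times\{\ell\}$. The next edges leave $(1,0)$ in the direction $(\nu_{F_3},1)$ and $(1,\ell)$ in the direction $(\nu_{F_4},-1)$. For $\ell=1$ this is impossible since $\nu_{F_3}\geq1$. For $\ell=2$ these two edges meet at height one with determinant $\nu_{F_3}+\nu_{F_4}\geq2$, contradicting smoothness. The claim is proved.

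\medskip
All the bundles $aL+2bG$ with $a,b\geq0$ are nef, so Section 2 applies with $L'=2G$. Let $Q$ be the polytope of $G$. The ring $A=k[Q]^{(2)}$ is Koszul by Lemma \ref{double}. By Lemma \ref{degeneration} and Proposition \ref{criterion}, it remains to construct a Koszul filtration for sheaves on $Y$.

Let $|Y|$ be the support of $Y$. A \emph{corner} is a special triangle with $\nu_\Delta=1$. On a corner $L$ has degree one and $G$ is trivial. A union of faces $Z\subseteq|Y|$ is \emph{full} if it contains every face of $|Y|$ whose lattice points all lie in $Z$. It is \emph{admissible} if it is full and has one of the following forms:
\begin{itemize}
\item[(a)] the union of two faces, possibly equal, which have a common vertex and are not two distinct non-hollow facets;
\item[(b)] the union of the three edges at a vertex;
\item[(c)] the union of a facet $F$ and a possibly empty set of adjacent corners.
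\end{itemize}
In case (c) fullness is automatic by Claim \ref{chords}. An admissible $Z$ contains at most one non-hollow facet. Also, among any three edges of $Z$ of length at least two, there are two that lie in a common facet of $P$.

We let $\FF$ consist of the following sheaves:
\begin{itemize}
\item[(i)] the sheaves $\OO_Z$ with $Z$ admissible of the form (a) or (b);
\item[(ii)] the vector bundles on an admissible $Z$ of the form (c) that are good on $F$ and trivial on each of the adjacent corners in $Z$.
\end{itemize}

\begin{claim}\label{first}
The family $\FF$ satisfies condition 1) of Definition \ref{filtration}.
\end{claim}

\noindent\emph{Proof of the claim.} Let $N$ be nef on $X$. A face $\sigma$ of $P$ determines a face $\sigma_N$ of the polytope of $N$, of dimension at most $\dim\sigma$. The lattice points of $\sigma_N$ form a basis of $H^0(\sigma,N)$, and there is no higher cohomology. If $\sigma$ and $\sigma'$ meet, then $(\sigma\cap\sigma')_N=\sigma_N\cap\sigma'_N$. For $\OO_Z$ as in (i), the Mayer--Vietoris sequence therefore shows that $\OO_Z$ is acyclic, and that $\overline\Gamma(\OO_Z)=k[Z_G]^{(2)}$, where $Z_G$ is the union of the corresponding faces of $Q$. Now apply part 3) of Lemma \ref{double}.

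Let $E$ be as in (ii), with corners $\Delta_j$. They are pairwise disjoint and each meets $F$ in a line, so there is an exact sequence
\begin{equation}\label{corners}
0\longrightarrow\bigoplus_jE|_{\Delta_j}\otimes\OO_{\PP^2}(-1)\longrightarrow E\longrightarrow E|_F\longrightarrow0.
\end{equation}
It follows that $E$ is acyclic. Since $G$ is trivial on the corners, it also follows that $\overline\Gamma(E)=\overline\Gamma(E|_F)$. The sections of $E$ generate it along $F$, and hence on each $\Delta_j$, where they are constant.

Put $U=M_F(E|_F)$ and $M=\bigoplus_{n\geq0}H^0(F,U(nG))$. As $H^0(X,G)$ generates $G$, the Koszul complex of sheaves with terms $\bigwedge^{n-q}H^0(X,G)\otimes U(qG)$ is exact on the surface $F$. Its complex of global sections is therefore exact at the $q$-th term as soon as $H^1(U((q-2)G))$ and $H^2(U((q-3)G))$ vanish. This holds for $q\geq3$ because $E|_F$ is good. Thus $\reg_SM\leq2$, and Lemma \ref{double} gives $\reg_AM^{(2)}\leq1$. The exact sequence
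$$0\longrightarrow M^{(2)}\longrightarrow H^0(E)\otimes k[F_G]^{(2)}\longrightarrow\overline\Gamma(E)\longrightarrow0$$
and part 3) of the same lemma show that $\reg_A\overline\Gamma(E)\leq0$. The claim is proved.

\medskip
From now on $\II_Z$ denotes the ideal of a subscheme $Z$ in $\OO_Y$. For the sheaves in (i) we have $M_Y(\OO_Z)=\II_Z$. For $E$ as in (ii) there is an exact sequence
$$0\longrightarrow H^0(E)\otimes\II_Z\longrightarrow M_Y(E)\longrightarrow M_Z(E)\longrightarrow0.$$
The bundle $M_Z(E)$ is trivial on the corners and restricts to $M_F(E|_F)$ on $F$. By the analogue of \eqref{corners}, the sheaf $M_Z(E)(L)$ is an extension of $M_F(E|_F)(L)$ by copies of the sheaves $\OO_{\Delta_j}$. All of these belong to $\FF$, by Proposition \ref{good}. So condition 2), and with it the theorem, reduces to the following statement.

\begin{claim}\label{second}
If $Z$ is admissible or empty, then $\II_Z(L)$ has a finite filtration with quotients in $\FF$.
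\end{claim}

\noindent\emph{Proof of the claim.} We go from $Y$ down to $Z$ through a chain of closed subschemes. For consecutive members $W\supset W'$ we check that $(\II_{W'}/\II_W)(L)$ is filtered by members of $\FF$.

\smallskip
\emph{Step 1: special triangles that are not corners.} Let $Y_1$ be obtained from $Y$ by lowering the multiplicity of these triangles to one. Then $\II_{Y_1}(L)$ is the direct sum of the sheaves $\OO_\Delta(L-Y_1)=\OO_{\PP^2}(\nu_\Delta-2)$. They are good because $\nu_\Delta\geq2$.

\smallskip
\emph{Step 2: non-hollow facets.} Let $F_1,\dots,F_r$ be the non-hollow facets of $|Y|$ that are not in $Z$. They have multiplicity one in $Y_1$. Each corner has at least two non-hollow neighbors, both odd, and so it is adjacent to some $F_j$. Let $B_j$ be the divisor obtained from $Y_1$ by changing the coefficient of $F_j$ to zero and that of every neighbor of $F_j$ to one. Consider the ideals
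$$J_j=\OO_X(-Y_1)+\OO_X(-B_1)+\dots+\OO_X(-B_j).$$
The colon ideal $J_{j-1}:\OO_X(-B_j)$ is the sum of the ideals of the positive parts $(Y_1-B_j)^+$ and $(B_i-B_j)^+$ for $i<j$. The first of these divisors is the reduced sum of $F_j$ and the adjacent corners. The divisor $(B_i-B_j)^+$ is the reduced sum of $F_j$ and of those adjacent corners that are not adjacent to $F_i$, plus components disjoint from $(Y_1-B_j)^+$. Since corners are pairwise disjoint, the colon ideal defines the union $Z_j$ of $F_j$ and the adjacent corners that are adjacent to no earlier $F_i$. Hence
$$(J_j/J_{j-1})(L)=\OO_{Z_j}(L-B_j).$$
On $F_j$ this line bundle is $K_{F_j}+L$, which is good by Proposition \ref{good} because $F_j$ has an interior lattice point. On a corner of $Z_j$ its degree is $1-(1+1-1)=0$. So it belongs to $\FF$.

We check that $J_r$ is radical on the chart of each vertex $v$. Let $f$ be the reduced equation of $|Y|$ there. If $v$ lies on no corner, then $f$ is the equation of $Y_1$. If $v$ lies on a corner adjacent to $F_j$, then $f$ is the product of the three coordinates and is divisible by the equation of $B_j$. In both cases $f\in J_r$. For any $j$, the equation of $B_j$ is a multiple of $f$ if $v\notin F_j$, and it is the product of the two coordinates other than $x_{F_j}$ if $v\in F_j$. Thus $J_r$ is generated by squarefree monomials, and it defines the union of all the faces of $|Y|$ other than $F_1,\dots,F_r$.

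\smallskip
In the remaining steps $W$ is a union of faces. To \emph{delete} a face $\sigma$ is to replace $W$ by the union $W'$ of its faces that do not contain $\sigma$. Let $Z_\sigma$ be the union of the faces of $W$ that do contain $\sigma$. Then $\II_{W'}/\II_W$ is the ideal of the reduced subscheme $Z_\sigma\cap W'$ in $Z_\sigma$. We delete only faces $\sigma\not\subseteq Z$ with a lattice point in their relative interior, as we did in Step 2. Consequently $W$ is always full and contains $Z$. Moreover every facet of $Z_\sigma$ is hollow, since the non-hollow facets that remain lie in $Z$.

\smallskip
\emph{Step 3: long edges.} We delete, one at a time, the edges $e\not\subseteq Z$ of length $\ell\geq2$. The set $Z_e$ is $e$ itself or a union of one or two hollow facets, and it is admissible by Claim \ref{chords}. Each of its facets is a trapezoid having $e$ as a row or, when $\ell=2$, possibly a triangle. Let $F,F'$ be the facets that meet $e$ only in an endpoint. Up to a factor that vanishes nowhere on $Z_e$, the interior lattice points of $e$ give the sections
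$$s_i=x_F^{\,i}\,x_{F'}^{\,\ell-i}\,w,\qquad 1\leq i\leq\ell-1,$$
where $w$ is the squarefree product of the equations of the facets that meet the trapezoids in their opposite rows. If $\ell\geq3$ then $F\cap F'\cap Z_e$ is empty. So in all cases the $s_i$ cut out on $Z_e$ the same subscheme as $x_Fx_{F'}w$, namely $Z_e\cap W'$. In other words they generate $(\II_{W'}/\II_W)(L)$.

Filter this sheaf by the subsheaves generated by $s_1,\dots,s_i$. The first quotient is $\OO_{Z_e}$ and the others are $\OO_{Z_e\cap F'}$. The set $Z_e\cap F'$ is a vertex, an edge, or two adjacent edges of $F'$. In the last case $F'$ has two hollow neighbors, so it is not a triangle and the two edges have no chord. Thus $Z_e\cap F'$ is admissible.

\smallskip
\emph{Step 4: vertices.} We delete, one at a time, the vertices $v\notin Z$. All the edges of $W$ at $v$ now have length one. So a facet of $Z_v$ is a unimodular triangle, or a trapezoid with $v$ on a row of length one. It follows that $h_F(v)\leq1$ for every facet $F$ meeting $Z_v$. Therefore $s_v$ cuts out the reduced subscheme $Z_v\cap W'$ on $Z_v$, and
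$$(\II_{W'}/\II_W)(L)\cong\OO_{Z_v}.$$
We have to show that $Z_v$ is admissible.

Suppose that $Z_v$ contains all three facets $F_1,F_2,F_3$ at $v$. By Claim \ref{chords} they are trapezoids. In the coordinates $u_i=h_{F_i}$, the facet $F_i'$ at the far end of the edge along the $u_i$-axis is given by
$$h_{F_i'}=1-u_i+\sum_{j\neq i}c_{ij}u_j.$$
Let $\{i,j,l\}=\{1,2,3\}$. If the edge along the $u_i$-axis is a row of $F_l$, then $c_{ji}=0$ and the opposite row $F_l\cap F_j'$ has length $1+c_{ij}$. Hence all the $c_{ij}$ are non-negative, and $c_{ij}c_{ji}=0$. By \eqref{standing}, for each $i$ some $c_{ij}$ is positive. After renumbering we thus have $c_{12},c_{23},c_{31}>0$. The edges $F_3\cap F_2'$, $F_1\cap F_3'$ and $F_2\cap F_1'$ have length at least two and have survived Step 3, so they lie in $Z$. But the six facets involved are distinct, so no two of these edges lie in a common facet. This contradicts the hypothesis on $Z$.

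So $Z_v$ has the form (a) or (b), and it remains to see that it is full. If it contains two facets, this follows from Claim \ref{chords}. Assume that it contains at most one. Then the only possible cycle of edges in $Z_v$ is the boundary of that facet. Since $W$ is full, it is therefore enough to exclude a chord $e\subseteq W$ of $Z_v$.

Such a chord does not contain $v$, and one of its endpoints $v'$ is joined to $v$ by an edge lying in no facet of $Z_v$. Let $\Delta$ be the facet of $P$ containing $vv'$ and $e$. The other endpoint $v''$ of $e$ lies in a face of $Z_v$ through $v$, and this face meets $\Delta$ in an edge $vv''$. So $\Delta$ is the unimodular triangle $vv'v''$, and its three edges lie in $W$. If $\Delta$ were not in $|Y|$, its three neighbors would be in $|Y|$. They are not triangles, so they would be odd and $\Delta$ would be special, a contradiction. Hence $\Delta\subseteq|Y|$. As $W$ is full we get $\Delta\subseteq W$, and so $\Delta\subseteq Z_v$. This is impossible because $e$ is a chord. Thus $Z_v$ is admissible.

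\smallskip
Every lattice point of $|Y|$ is a vertex or lies in the relative interior of a long edge or of a non-hollow facet. So after Step 4 we are left with the faces of $|Y|$ whose lattice points all lie in $Z$. Their union is $Z$, because $Z$ is full. This proves Claim \ref{second} and completes the proof of the theorem.
\end{proof}

\begin{corollary}\label{normal}
Every normal standard graded toric ring of Krull dimension at most four with an isolated singularity is Koszul. The toric ideal of every smooth lattice polytope of dimension at most three is generated by quadrics.
\end{corollary}

\begin{proof}
Both statements concern rings $R(X,L)$ with $X$ smooth of dimension at most three. For threefolds apply Theorem \ref{main}, and for surfaces Corollary \ref{cayley} with $r=1$. In lower dimension these are Veronese subrings of polynomial rings.
\end{proof}

\begin{remark}
The argument does not produce a quadratic Gr\"obner basis, and it does not settle the conjecture in dimension four or more. The dimension is used both in Lemma \ref{peel} and in Lemma \ref{double}. The latter fails for $4$-polytopes, since the double of a lattice $4$-polytope need not be normal.
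\end{remark}

\end{document}
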